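\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cind}{c-Ind}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\newcommand{\iHom}{\underline{\RHom}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Hh}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
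\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Lo}{\otimes^{\mathrm{L}}}
\newcommand{\At}{\widetilde{A}}

\title{On the categorical $p$-adic Langlands correspondence for principal series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a split reductive group over a $p$-adic field $F$, with simply connected derived group.
When $[F:\Qp]\geq 4$, we embed the derived category generated by the principal series of a regular Weyl orbit fully faithfully into coherent sheaves on a stack of Galois representations.
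Parabolic induction goes to the spectral Eisenstein functor.
This holds for unitary Banach representations, for every $p$, and for smooth $p$-power torsion representations when $\mu_p\not\subset F$.
We prove a geometric lemma on each side, and then a rigidity theorem showing that these lemmas determine the two categories.
When $[F:\Qp]\leq 3$, we obtain the comparison only for graded Ext algebras.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Context}

Fix an extension $F/\Qp$ of finite degree $d$ and a split connected reductive group $G$ over $F$ with simply connected derived group.
Write $\widehat G$ for the dual group and $\cG_F$ for the absolute Galois group of $F$.

For $F=\Qp$, Breuil and Herzig \cite{BH} attach to a generic ordinary Galois representation a representation of $G$ assembled from the principal series of one Weyl orbit.
Hauseux \cite{Hau1,Hau2} showed that the assembly is forced.
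He computed $\Ext^1$ between these principal series, ruled out certain successive extensions of three of them, and deduced the uniqueness conjectured in \cite{BH}.
For general $F$, distinct members of the orbit have no extensions below degree $d$, so one has to work in the derived category.
The higher Ext groups were computed by Hauseux \cite{Hau1,Hau3}, subject to a conjecture of Emerton, and by Heyer \cite{Hey} in the category of all smooth representations.
These groups do not determine the derived category: one also needs their products and higher products.

Emerton, Gee and Hellmann \cite[\S 6.1]{EGH} conjecture that the derived category of smooth $p$-power torsion representations of $\GL_n(F)$ embeds into coherent sheaves on a stack of Galois parameters.
As for $\ell\neq p$ \cite{Hel}, one expects parabolic induction to become the spectral Eisenstein functor.
For $\GL_2(\Qp)$, embeddings have been constructed from the work of Colmez and Pa\v{s}k\={u}nas \cite{Pas} by Johansson, Newton and Wang-Erickson \cite{JNWE} and by Dotto, Emerton and Gee \cite{DEG}; see \cite{Dow} for $p=3$.
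Those constructions are special to that group.

\subsection*{Main results}

Let $T\subset G$ be a split maximal torus and $W$ the Weyl group.
Let $E/\Qp$ be finite, with ring of integers $\OO$ and residue field $k$.
We treat two cases together.
Each has a base ring $K$ with residue field $\kappa$, a character $\chi$, and a $K$-linear category $D(G)$.
\begin{itemize}
\item \emph{Integral case.} Here $K=\OO$, the character $\chi:T\to k^\times$ is smooth, and $F$ contains no primitive $p$-th root of unity. The category $D(G)$ is the bounded derived category of smooth representations on torsion $\OO$-modules.
\item \emph{Banach case.} Here $K=E$, the character $\chi:T\to\OO^\times$ is continuous, and $p$ is arbitrary. The category $D(G)$ is the previous one with $p$ inverted in the morphism complexes. An admissible unitary Banach representation $\Pi$ with unit ball $\Pi^0$ is viewed as the object $\Pi/\Pi^0$.
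\end{itemize}
We assume throughout that $\chi$ is \emph{regular}: its stabiliser in $W$ is trivial.
This is strong genericity in the sense of \cite{Hau2}.
In the Banach case nothing is assumed about the reduction of $\chi$.

For a Borel subgroup $B\supset T$, let $i_B$ be parabolic induction with the cyclotomic twist of \cite{BH}.
Let $\cC_G\subset D(G)$ be the thick subcategory generated by the $|W|$ principal series $i_B\chi$.
Let $R$ be the universal deformation ring of $\chi$.
Then $\cC_T$ is the category of bounded complexes of $R$-modules with finite length cohomology.

The character $\chi$ defines a parameter $\varphi:\cG_F\to\widehat T(\kappa)$.
Its stack of deformations to $\widehat G$ has a natural algebraisation $\fX=[\Spec A/\widehat T]$.
The locus of triangular deformations attached to $B$ defines a spectral Eisenstein functor $\Eis_B:\cC_T\to D^b_{\mathrm{coh}}(\fX)$.
Our main result is the following (Theorem~\ref{theo:main}).

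\begin{theo}\label{theo:1}
Suppose $d\geq4$.
There is a fully faithful exact $K$-linear functor
\[
\fA:\cC_G\longrightarrow D^b_{\mathrm{coh}}(\fX)
\]
such that $\fA\circ i_B\simeq\Eis_B$ for every Borel subgroup $B\supset T$.
\end{theo}

The theorem covers every root system, and it allows $\fX$ to be singular and the principal series to be reducible.
For instance, in the Banach case it applies to the orbit of $\Ind_B^G1$.
Compatibility with all parabolic subgroups follows (Corollary~\ref{coro:par}).

Both sides have the same explicit model.
Let $\delta(B,B')$ be the number of roots of $B$ which are not roots of $B'$.
The \emph{nil-Coxeter category} $\cN=\cN_G$ is the graded category whose objects are the Borel subgroups containing $T$, with $\cN(B,B')=\Z\tau_{B,B'}$ in degree $d\,\delta(B,B')$ and
\[
\tau_{B',B''}\,\tau_{B,B'}=
\begin{cases}
\tau_{B,B''}&\text{if }\delta(B,B')+\delta(B',B'')=\delta(B,B''),\\
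0&\text{otherwise.}
\end{cases}
\]
Let $I$ be the injective hull of $\kappa$ over $R$, viewed as an ind-object of $\cC_T$.
Let $\cA_G$ and $\cA'_G$ be the dg categories formed by the ind-objects $i_BI$ and $\Eis_BI$ respectively.
We prove the following (Theorem~\ref{theo:formal}).

\begin{theo}\label{theo:2}
For every $F$, the graded categories $\Hh^\bullet\cA_G$ and $\Hh^\bullet\cA'_G$ are isomorphic to $R\otimes\cN$.
If $d\geq4$, then $\cA_G$ and $\cA'_G$ are quasi-isomorphic to $R\otimes\cN$ with zero differential.
\end{theo}

So for $d\geq 4$ the category $\cC_G$ depends only on $K$, $d$, $\dim T$ and the arrangement of root hyperplanes.
In particular all higher products are determined (Corollary~\ref{coro:yoneda}).

\begin{coro}
Suppose $d\geq4$. In the Banach case, the dg algebra $\REnd(\bigoplus_Bi_B\chi)$ is formal, with cohomology $\bigwedge^\bullet\Hom_{\mathrm{cont}}(T,E)\otimes\cN$.
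\end{coro}

These results have limits.
For $d\leq3$, and so for $F=\Qp$, we prove only the first assertion of Theorem~\ref{theo:2}.
We do not treat non-regular characters, and $\cC_G$ need not contain the subquotients of a reducible principal series.
Finally, $\fA$ depends on choices, and we do not compare it with patched modules.

\subsection*{Methods}

The proof is local.
In Section~\ref{sec:adj} we compute morphisms between inductions from two parabolic subgroups, once for representations and once for sheaves.
The two answers have the same form.
The first computation is an integral version of a special case of Heyer's geometrical lemma \cite{Hey}, which itself extends the Bruhat filtration computations of \cite{Hau1,Hau2,Hau3}.
The second is a weight argument of the kind used in \cite{HL}.

The main new ingredient is the formality criterion of Section~\ref{sec:rig}.
The obstructions to formality lie in the Hochschild cohomology of $R\otimes\cN$, which is far from zero.
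We grade it by the number of times a sequence of chambers recrosses each root hyperplane, and identify each graded piece with the cohomology of a space of arcs.
If some hyperplane is not recrossed, the obstruction is detected on pairs of opposite maximal parabolic subgroups, and it vanishes by induction.
If every hyperplane is recrossed, it vanishes for reasons of degree once $d\geq4$.

The Tor groups of $\cN$ are the magnitude homology groups studied by Koizumi and Liu \cite{KL,Koi}.
We need the two-sided version, and we do not use their results.
The poset in \S\ref{ssec:gal} is modelled on Berger's complete graph poset \cite{Ber}, and the spaces of arcs are contact loci as in \cite{BT}.
The use of torsion-free obstruction groups follows an idea of Kaledin \cite{Kal}.

\subsection*{Notation and conventions}

We identify algebraic groups over $F$ with their $F$-points.
All parabolic and Levi subgroups contain $T$.
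We write $\Phi_H$ for the roots of $T$ in $H$, and $\Phi=\Phi_G$.
For a parabolic subgroup $P$ of $G$, or of a Levi subgroup, $\rho_P$ and $\rho_P^\vee$ are the half-sums of the roots and of the coroots of its unipotent radical.
The cyclotomic character of $F^\times$ is $\varepsilon(x)=\mathrm{N}_{F/\Qp}(x)\,|\mathrm{N}_{F/\Qp}(x)|_p$.

For each Levi subgroup $M$ we choose $\zeta_M\in X^*(M)\otimes\mathbb Q$ such that $\rho_B+\zeta_M\in X^*(T)$ for the Borel subgroups $B$ of $M$, with $\zeta_T=0$.
This is the only use of the hypothesis on the derived group.
If $P\subset M'$ has Levi subgroup $M$, we put
\[
i_PX=\Ind_P^{M'}\big(X\otimes\varepsilon\circ(\rho_P+\zeta_{M'}-\zeta_M)\big).
\]
These functors are transitive.
We define $\cC_M$ as we defined $\cC_G$.

Derived categories carry their dg enhancements and are idempotent complete.
In both cases $R$ is a power series ring over $K$ in $(d+1)\dim T$ variables.

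\numberwithin{theo}{subsection}

\section{Computation of derived adjoints}\label{sec:adj}

Throughout this section, $P=MN$ and $Q$ are parabolic subgroups of $G$, and the Levi subgroup $L$ of $Q$ is contained in $M$.
We put
\[
Q_M=Q\cap M,\qquad P'=Q_MN,\qquad \Sigma=\Phi_N\setminus\Phi_Q,\qquad\delta=|\Sigma|.
\]
Then $\rho_{P'}=\rho_P+\rho_{Q_M}=\rho_Q+\sum_{\alpha\in\Sigma}\alpha$, and likewise for coroots.

\subsection{Homology of unipotent groups}

For a $p$-adic Lie group $H$ with compact open subgroup $H_0$, let $\Lambda(H)=\OO[H]\otimes_{\OO[H_0]}\OO[\![H_0]\!]$.
The derived category of smooth torsion representations embeds fully faithfully into that of $\Lambda(H)$-modules \cite[Proposition E.2.2]{EGH}.

A unipotent group $U$ is an increasing union of compact open subgroups $U_n$.
For a smooth representation $V$ we set $\Hh_j(U,V)=\varinjlim_n\Tor_j^{\Lambda(U_n)}(\OO,V)$.
These functors satisfy the Hochschild--Serre spectral sequence.
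For a representation $V$ of $P$, the groups $\Hh_j(N,V)$ are the homology groups of $\Lambda(M)\Lo_{\Lambda(P)}V$, and they are smooth representations of $M$.

If $U\subset H'\subset H$ are closed subgroups and $U$ is normal in $H$, then
\begin{equation}\label{eq:cind}
\Hh_j(U,\cind_{H'}^HV)\cong\cind_{H'/U}^{H/U}\Hh_j(U,V).
\end{equation}
Indeed, $\Hh_j(U,-)$ is additive and commutes with filtered colimits.
So the left side is the space of compactly supported sections of an equivariant sheaf on $H/H'$ with stalk $\Hh_j(U,V)$.

\begin{lemm}\label{lemm:unip}
Let $Y$ be a torsion $\OO$-module.
The $N$-homology of $C_c^\infty(N/(N\cap Q),Y)$ is concentrated in degree $d\delta$.
In that degree it is naturally isomorphic to $Y$, with $T$ acting by $\varepsilon\circ\sum_{\alpha\in\Sigma}\alpha$.
\end{lemm}

\begin{proof}
Let $F_0\subset F$ be a lattice.
The Koszul complex gives $\Hh_j(F_0,Y)=Y\otimes\bigwedge^jF_0$.
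For $j>0$ the map induced by $F_0\subset p^{-1}F_0$ is divisible by $p$.
Hence $\Hh_\bullet(F,Y)=Y$, in degree $0$.
By d\'evissage the same holds for $N\cap Q$.

The $F_0$-homology of $C_c^\infty(F,Y)$ is $C_c^\infty(F/F_0,Y)\otimes\bigwedge^dF_0$, in degree $d$.
For $F_0\subset F_1$, the transition map sums over the fibres of $F/F_0\to F/F_1$ and divides the second factor by $[F_1:F_0]$.
So the colimit is $Y$, and $a\in F^\times$ acts on it by $\varepsilon(a)$.

Now add the root groups of $\Sigma$ to $N\cap Q$ one at a time, by decreasing height with respect to a Borel subgroup containing $N$.
Each subgroup obtained is normal in the next.
We conclude by \eqref{eq:cind} and the Hochschild--Serre spectral sequence.
\end{proof}

\subsection{Computation on an induced representation}

\begin{prop}\label{prop:aut}
There is an equivalence, natural in $Y\in\cC_L$ and $X\in\cC_M$,
\[
\RHom_G(i_QY,i_PX)\simeq\RHom_M(i_{Q_M}Y,X)[-d\delta].
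\]
\end{prop}

\begin{proof}
Write $X'$ for the twist of $X$ in the definition of $i_PX$, and $Y'$ for the twist of $Y$.
The left side is $\RHom_P(i_QY,X')$.
For $\Omega\subset G/Q$ locally closed, let $C_c(\Omega)$ be the compactly supported sections over $\Omega$ of the sheaf whose global sections are $i_QY$.
Put $\Omega_0=PQ/Q$.

\emph{Step 1: the orbit $\Omega_0$.}
Let $Y$ be any smooth representation of $L$.
Then $C_c(\Omega_0)=\Ind_{P'}^PC_c^\infty(N/(N\cap Q),Y')$.
By \eqref{eq:cind} and Lemma~\ref{lemm:unip}, its $N$-homology is concentrated in degree $d\delta$, where it equals $\Ind_{Q_M}^M(Y'\otimes\psi)$.
Here $\psi$ is a character of $Q_M$, by naturality in the $\OO$-module $Y'$.
Root groups consist of commutators, so $\psi$ is determined by its restriction to $T$, which is $\varepsilon\circ(\rho_{P'}-\rho_Q)$.

Compute $\Lambda(M)\Lo_{\Lambda(P)}-$ with a fixed bimodule resolution, and truncate.
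This identifies $\Lambda(M)\Lo_{\Lambda(P)}C_c(\Omega_0)$ with $\Ind_{Q_M}^M(Y'\otimes\psi)[d\delta]$, naturally for bounded complexes $Y$.
Comparing twists, we get for all $X$ and $Y$
\begin{equation}\label{eq:main}
\RHom_P(C_c(\Omega_0),X')\simeq\RHom_M(i_{Q_M}Y,X)[-d\delta].
\end{equation}

\emph{Step 2: the other orbits.}
Choose a $P$-stable open set $\Omega$ in which $\Omega_0$ is closed.
We claim that the natural maps $i_QY\leftarrow C_c(\Omega)\to C_c(\Omega_0)$ become equivalences after applying $\RHom_P(-,X')$.
It suffices to treat generators.
So let $i_QY=i_{B'}\chi$ and $X'=\Ind_B^P(\chi\,\varepsilon\circ(\rho_B+\zeta_G))$, with $B'\subset Q$ and $B\subset P$.

The cokernel of the first map and the kernel of the second are filtered by spaces of sections over orbits $BwB'/B'$ with $w\neq1$.
We have $i_{B'}\chi\cong i_{wB'w^{-1}}(w\chi)$.
So by Frobenius reciprocity and \eqref{eq:main} for the pair $(B,wB'w^{-1})$, such an orbit contributes a shift of $\RHom_T(w\chi,\chi)$.
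This vanishes because $w\chi\neq\chi$.
\end{proof}

\subsection{The stack of parameters}

For $\alpha\in\Phi$, let $\widehat U_\alpha\subset\widehat G$ be the root group of $-\alpha^\vee$.
If $H$ is an intersection of parabolic subgroups, let $\widehat H$ be generated by $\widehat T$ and the $\widehat U_\alpha$ with $\alpha\in\Phi_H$.
Identify a big cell of $\widehat G$ with $\widehat T\times\prod_\alpha\widehat U_\alpha$.
The coordinate $u_\alpha$ has weight $\alpha^\vee$ under conjugation by $\widehat T$.

Regularity implies that $\chi\circ\alpha^\vee\neq1$ for all $\alpha$, and that the centraliser of $\varphi$ is $\widehat T$.
Choose $g_\alpha\in\cG_F$ with $\alpha^\vee(\varphi(g_\alpha))\neq1$.
Consider the continuous lifts $\widetilde\varphi$ of $\varphi$ to artinian local $K$-algebras such that $u_\alpha(\widetilde\varphi(g_\alpha))=0$ for all $\alpha$.
To first order these equations define a complement to the coboundaries.
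By induction on the length, every lift is conjugate to such a lift by a unique infinitesimal element of $\prod_\alpha\widehat U_\alpha$.

These lifts are pro-represented by a ring $\widehat A$ with an action of $\widehat T$, and $[\Spf\widehat A/\widehat T]$ is the deformation stack of $\varphi$.
Let $A$ be the direct sum of the weight spaces of $\widehat A$, and put $\fX=[\Spec A/\widehat T]$.
Sheaves on $\fX$ are $X_*(T)$-graded $A$-modules.
Let $A_H$ be the quotient of $A$ defined by the $\widehat H$-valued lifts.
Thus $A_T=R$.

Let $\psi_\alpha:\cG_F\to R^\times$ be the composite of $-\alpha^\vee$ with the universal $\widehat T$-valued lift.
Put $h_\alpha=\dim\Hh^2(\cG_F,\kappa\otimes\psi_\alpha)\in\{0,1\}$.
Take variables $x_{\alpha,j}$ of weight $\alpha^\vee$, for $1\leq j\leq d+h_\alpha$.
Let $\At_H$ be the direct sum of the weight spaces of $R[\![x_{\alpha,j}:\alpha\in\Phi_H]\!]$.
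It is a noetherian ring, and we write $\At=\At_G$.

\begin{lemm}\label{lemm:pres}
There are elements $f_\alpha\in\At$ of weight $\alpha^\vee$, one for each $\alpha$ with $h_\alpha=1$, such that $A_H=\At_H/(f_\alpha:\alpha\in\Phi_H)$ for every $H$.
The $f_\alpha$ with $\alpha\in\Phi_H$ form a regular sequence in $\At_H$.
\end{lemm}

\begin{proof}
Since $R$ is formally smooth, the projection from the weight zero part of $A$ to $R$ has a section.
The tangent space of $\widehat A$ is $\Hh^1(\cG_F,\widehat{\mathfrak g})$, and the dual of its space of minimal relations embeds equivariantly into $\Hh^2(\cG_F,\widehat{\mathfrak g})$ \cite[\S 1.6]{Maz}.
We have $\Hh^2(\cG_F,\kappa)=0$ in both cases.
So the Euler characteristic formula gives the presentation of $A$, where for now some $f_\alpha$ might be zero.

Let $\lambda\in X^*(T)$ define $P$, so that $\Phi_P=\{\alpha:\langle\lambda,\alpha^\vee\rangle\geq0\}$.
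In the big cell, $\widehat P$ is cut out by functions of negative $\lambda$-weight, and its own functions have non-negative $\lambda$-weight.
Hence $A_P$ is the quotient of $A$ by all homogeneous elements of negative $\lambda$-weight.
This gives the presentation for $P$, and then for every $H$.

It remains to show that $\dim\widehat A_H\leq\dim R+d|\Phi_H|$.
Write $f_\alpha\equiv\sum_jt_{\alpha,j}x_{\alpha,j}$ modulo $(x)^2$, with $t_{\alpha,j}\in R$.
The module $R^{d+1}/(t_\alpha)$ is the weight $\alpha^\vee$ part of the conormal module of $\Spec R$.
It therefore corepresents $\Hh^1(\cG_F,-\otimes\psi_\alpha)$ on modules of finite length.
The cohomology of $\psi_\alpha$ is computed by a complex $R^{d+1}\to R$ in degrees $1$ and $2$.
By comparing Fitting ideals and using local duality, the $t_{\alpha,j}$ cut out the locus $\psi_\alpha=\varepsilon$.

Suppose that $s$ of these loci pass through a point $y\in\Spec R$.
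By regularity, no difference of two of the corresponding coroots is a coroot.
So these coroots are pairwise non-acute, and they span a space of dimension at least $s/2$.
Hence $y$ has height at least $(d+1)s/2\geq s$.
The fibre over $y$ of
\[
R[x_{\alpha,j}:\alpha\in\Phi_H]\big/\big(\textstyle\sum_jt_{\alpha,j}x_{\alpha,j}:\alpha\in\Phi_H,\ h_\alpha=1\big)
\]
has dimension at most $d|\Phi_H|+s$.
So this ring has dimension at most $\dim R+d|\Phi_H|$.
It surjects onto the $(x)$-adic graded ring of $\widehat A_H$, which proves the bound.
\end{proof}

\subsection{Computation on an Eisenstein sheaf}

Let $\lambda$ define $P$.
The $\lambda$-weight zero part of $A_P$ is $A_M$, and this inclusion corresponds to the projection $\widehat P\to\widehat M$.
Write $\langle\nu\rangle$ for the shift which raises weights by $\nu$, and set
\[
\Eis_PX=A_P\Lo_{A_M}X\langle d\rho_P^\vee\rangle.
\]
For $A_M$-modules we use weights in the coset $d\rho_B^\vee+X_*(T)$, where $B$ is any Borel subgroup of $M$.
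A fixed shift identifies this category with the usual one.

By Lemma~\ref{lemm:pres}, $A_P$ is the quotient of a polynomial ring over $A_M$ by a regular sequence.
The sequence remains regular over $A_{Q_M}$, where the quotient is $A_{P'}$.
Hence the functors $\Eis_P$ preserve bounded coherent complexes and are transitive.
Let $\cE_M$ be the thick subcategory generated by the objects $\Eis_B\kappa$ for $B\subset M$.
We identify $\cE_T$ with $\cC_T$.

\begin{prop}\label{prop:gal}
There is an equivalence, natural in $X\in\cE_M$ and $Y\in\cE_L$,
\[
\RHom(\Eis_PX,\Eis_QY)\simeq\RHom(X,\Eis_{Q_M}Y)[-d\delta].
\]
\end{prop}

\begin{proof}
Write $\iHom$ for the graded Hom complex.
Put $H=P\cap Q$, and note that $\Phi_Q\setminus\Phi_H=-\Sigma$.
The objects $A_M$, $X$ and $Y$ have $\lambda$-weight zero.
By adjunction, we must compute the part of $\iHom_A(A_P,\Eis_QY)$ of $\lambda$-weight $n_0=\langle\lambda,d\rho_P^\vee\rangle$.

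\emph{Step 1: duality.}
Let $A'=\At_Q/(f_\alpha:\alpha\in\Phi_H)$, which is an $A_L$-algebra.
By Lemma~\ref{lemm:pres}, $A_Q$ and $A_H$ are the quotients of $A'$ by the regular sequences $(f_\alpha)$ and $(x_{\alpha,j})$, with $\alpha\in-\Sigma$.
For each such $\alpha$, the second sequence has $d$ more terms of weight $\alpha^\vee$ than the first.
Apply self-duality of the two Koszul complexes to $A'\Lo_{A_L}Y$, and compare the results.
We obtain
\begin{equation}\label{eq:dual}
\iHom_{A_Q}(A_H,\Eis_QY)\simeq A_H\Lo_{A_L}Y\langle d\rho_{P'}^\vee\rangle[-d\delta].
\end{equation}
This complex has $\lambda$-weights at least $n_0$.
Its part of weight $n_0$ is $\Eis_{Q_M}Y\langle d\rho_P^\vee\rangle[-d\delta]$.

\emph{Step 2: the excess directions.}
The map $A_P\Lo_AA_Q\to A_H$ gives a natural $A_P$-linear map from \eqref{eq:dual} to $\iHom_A(A_P,\Eis_QY)$.
We show that it is an equivalence in $\lambda$-weight $n_0$.

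For $\alpha\notin\Phi_P$, write $f_\alpha=\sum g_{\alpha,\beta,j}x_{\beta,j}$ with $\beta\notin\Phi_P$ and homogeneous coefficients.
Both the $f_\alpha$ and the $x_{\beta,j}$ form regular sequences in $\At/(f_\gamma:\gamma\in\Phi_P)$.
By Tate's theorem \cite[Theorem 4]{Tat}, $A_P$ therefore has a free resolution over $A$ with exterior variables $y_{\beta,j}$ and divided power variables $\eta_\alpha$, where
\[
\partial y_{\beta,j}=x_{\beta,j},\qquad\partial\eta_\alpha=\textstyle\sum g_{\alpha,\beta,j}\,y_{\beta,j}.
\]
Tensor it with $A_Q$, and call a variable \emph{excess} if its root is not in $\Phi_Q$.

An excess $y$ has zero differential.
The differential of an excess $\eta$ involves only excess $y$'s, as one sees from the weights for a cocharacter defining $\widehat Q$.
Give filtration degree $2$ to each excess $y$ and degree $1$ to each excess $\eta$.
The graded pieces of the resulting decreasing filtration are copies of the Tate resolution of $A_H$ over $A_Q$, multiplied by monomials in the excess variables.
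Only finitely many of them contribute to each cohomological degree, since $\Eis_QY$ is bounded.

Every non-constant monomial has negative $\lambda$-weight.
By \eqref{eq:dual}, its contribution has $\lambda$-weights greater than $n_0$.
Only the constant monomial remains.
\end{proof}

\section{Rigidity}\label{sec:rig}

\subsection{Galleries and arcs}\label{ssec:gal}

Let $V$ be the real span of the coroots, $r=\dim V\geq1$, and $\cH$ the set of root hyperplanes.
Chambers correspond to Borel subgroups, and intersections of hyperplanes (flats) to Levi subgroups.

Let $\Gamma$ be the simplicial set whose $n$-simplices are all sequences $\sigma=(B_0,\dots,B_n)$ of chambers.
Let $c_H(\sigma)$ be the number of $i$ such that $H$ separates $B_{i-1}$ from $B_i$.
The \emph{excess} of $\sigma$ is $\be=(e_H)\in\N^{\cH}$, where $e_H=\lfloor c_H(\sigma)/2\rfloor$.
With $|\be|=\sum_He_H$, we have
\begin{equation}\label{eq:excess}
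\textstyle\sum_i\delta(B_{i-1},B_i)=\delta(B_0,B_n)+2|\be|.
\end{equation}
Let $\Gamma_{\leq\be}$ consist of the simplices of excess at most $\be$ in each coordinate.
Let $\Gamma_{<\be}\subset\Gamma_{\leq\be}$ consist of those whose excess differs from $\be$.
Put $\Hh^\be_\bullet=\Hh_\bullet(\Gamma_{\leq\be},\Gamma_{<\be};\Z)$.
For a set $\cQ$ of chambers, define $\Gamma(\cQ)$ and $\Hh_\bullet^\be(\cQ)$ using only the chambers in $\cQ$.

A \emph{flag} is a maximal chain of Levi subgroups $T=M_0\subset\dots\subset M_r=G$, with flats $V=Y_0\supset\dots\supset Y_r=0$.
The \emph{level} of $H$ is the least $i$ with $Y_i\subset H$.
Choose $z_i\in Y_{i-1}\setminus Y_i$ and real numbers $0<s_1\ll\dots\ll s_r$.
The points $\sum\pm s_iz_i$ lie in $2^r$ distinct chambers, which form the \emph{cube} of the flag.
The $i$-th sign decides on which side of each hyperplane of level $i$ the point lies.
The flag is \emph{adapted} to $\be$ if $e_H=e_i$ depends only on the level $i$ of $H$, and $e_1\geq\dots\geq e_r$.

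\begin{prop}\label{prop:gallery}
Let $\be\in\N^\cH$.
\begin{enumerate}
\item The group $\Hh_a^\be$ is free of finite rank, and is zero for $a>2|\be|+r$.
\item It is spanned by the images of the groups $\Hh_a^\be(\cQ)$, where $\cQ$ runs over the cubes of the flags adapted to $\be$. These groups are also free.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: passage to arcs.}
Fix $l\geq\max_He_H$ and put $U=V^{2l+2}$.
Let $\Pi$ be the set of pairs $(\bm,B)$, with $B$ a chamber and $0\leq m_H\leq2l+1$ for $H\in\cH$.
Declare $(\bm,B)\leq(\bm',B')$ if $m_H\leq m'_H$ for all $H$, with strict inequality whenever $H$ separates $B$ from $B'$.

The \emph{type} of a simplex $\sigma$ is $((c_H(\sigma))_H,B_n)$.
The \emph{type} of $v=(v_0,v_1,\dots)\in U$, when it is defined, is the following pair $(\bm,B)$.
The integer $m_H$ is the least $i$ with $v_i\notin H$, and $B$ contains $\sum\epsilon^iv_i$ for small $\epsilon>0$.
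For $\pi=(\bm,B)\in\Pi$, let $\Gamma_\pi$ and $U_\pi$ consist of the elements of type at most $\pi$.

The simplicial set $\Gamma_\pi$ is stable under appending $B$, so it is contractible.
Let $\alpha_H$ be an equation of $H$ which is positive on $B$.
Then $U_\pi$ is the open set on which, for each $H$,
\begin{equation}\label{eq:Upi}
\alpha_H(v_i)\neq0\text{ for some }i<m_H,\quad\text{or}\quad\alpha_H(v_{m_H})>0.
\end{equation}
It is also contractible: move the coordinates $v_i$ linearly to a point of $B$, one at a time, from the last to the first.

Choose a base point in each chamber.
A point $x$ of the simplex $(B_0,\dots,B_n)$ gives a step function $\gamma_x:[0,1]\to V$.
Its successive values are the base points of the $B_i$, and its step lengths are the barycentric coordinates of $x$.
Define
\[
\phi:|\Gamma|\to U,\qquad\phi(x)=\Big(\int_0^1t^i\gamma_x(t)\,dt\Big)_{i}.
\]
If $\alpha_H\circ\gamma_x$ changes sign exactly at $t_1,\dots,t_c$, then $\int\prod_j(t-t_j)\,\alpha_H(\gamma_x(t))\,dt$ is non-zero.
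Its sign is that of $\alpha_H\circ\gamma_x$ near $t=1$.
By \eqref{eq:Upi}, it follows that $\phi(|\Gamma_\pi|)\subset U_\pi$.

For a downward closed subset $\Pi'\subset\Pi$, consider the elements of $\Gamma$ and of $U$ with type in $\Pi'$.
Then $\phi$ induces an isomorphism between the homology groups of these two spaces.
This is clear if $\Pi'$ is empty or has a greatest element, and follows in general by Mayer--Vietoris and induction on $|\Pi'|$.
In particular $\Hh^\be_\bullet\cong\Hh_\bullet(U_{\leq\be},U_{<\be})$, where these two sets are defined by the conditions $\lfloor\bm/2\rfloor\leq\be$ and $\lfloor\bm/2\rfloor<\be$.
The isomorphism does not depend on the base points, since chambers are convex.

\emph{Step 2: the contact locus.}
Put $w_k=v_{2k}+\sqrt{-1}\,v_{2k+1}$, and view $v$ as the arc $\sum_kw_kt^k$ in $V_{\mathbb C}$.
Then $U_{\leq\be}$ is the set of arcs with order of contact at most $e_H$ with each $H$.
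Let
\[
X_k=\bigcap_{e_H>k}H_{\mathbb C},\qquad\LL=\prod_kX_k,\qquad Z=\prod_k\Big(X_k\setminus\bigcup_{e_H=k}H_{\mathbb C}\Big).
\]
We have $U_{<\be}=U_{\leq\be}\setminus\LL$ and $U_{\leq\be}\cap\LL=Z$.
The Thom isomorphism gives $\Hh_a^\be\cong\Hh_{a-2c}(Z)$, where $c$ is the complex codimension of $\LL$.

Suppose that $Z$ is non-empty.
Then $H\supset X_k$ if and only if $e_H>k$.
So the adapted flags are exactly those which contain all the $X_k$, and $c=\sum_ie_i\leq|\be|$.
The $k$-th factor of $Z$ is homotopy equivalent to a hyperplane complement in $X_k/X_{k-1}$, where $X_{-1}=0$.
The dimensions of these quotients add up to $r$.

The complement $C$ of a complex arrangement has free homology, which vanishes above its complex dimension.
If $C'$ and $C''$ are the complements for the deletion of a hyperplane and for the restriction to it, there is an exact sequence
\[
0\to\Hh_{a-1}(C'')\to\Hh_a(C)\to\Hh_a(C')\to0,
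\]
in which the first map is the tube map \cite[\S 5.4]{OT}.
This proves (i).
By induction on the number of hyperplanes, it also shows that $\Hh_a(C)$ is spanned, for $a>0$, by the tubes around the hyperplanes.
Iterating and using the K\"unneth formula, we find that $\Hh_\bullet(Z)$ is spanned by the images of the homology of the tori
\begin{equation}\label{eq:torus}
\Big\{\sum_ia_iz_it^{e_i}:|a_i|=s_i\Big\}\subset Z
\end{equation}
attached to the adapted flags.

\emph{Step 3: tori and cubes.}
Fix an adapted flag with cube $\cQ$.
Let $U'_{\leq\be}$ and $Z'\simeq(\mathbb C^\times)^r$ be the spaces attached to the coordinate hyperplanes of the basis $(z_i)$ and to $(e_1,\dots,e_r)$.
The linear space $\LL$ is the same for both arrangements.
Take the points $\sum\pm s_iz_i$ as base points.
On $\Gamma(\cQ)$, the map $\phi$ is then also the map of Step 1 for the coordinate arrangement.
Hence $\Hh_a^\be(\cQ)\cong\Hh_{a-2c}(Z')$, which is free.

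On $\Gamma(\cQ)$ we can write $\phi(x)=\sum_is_i\phi_i(x)z_i$, with polynomials $\phi_i(x)\in\mathbb C[t]$ that do not depend on the $s_i$.
The space $|\Gamma(\cQ)_{\leq\be}|$ is compact.
So there is $b>1$ such that, for $x$ in this space with $\phi(x)\in\LL$, the coefficient of $t^{e_i}$ in $\phi_i(x)$ has modulus in $(1/b,b)$.
Let $\LL^\circ\subset\LL$ be the open set on which the coefficient of $z_it^{e_i}$ has modulus in $(s_i/b,bs_i)$ for all $i$.
It retracts onto the torus \eqref{eq:torus}, and $\LL^\circ\subset Z'$ is a homotopy equivalence.
If the ratios $s_{i+1}/s_i$ are large enough, then $\LL^\circ\subset Z$.

Thus $\phi$ maps $|\Gamma(\cQ)_{\leq\be}|$ into the open set $(U_{\leq\be}\cap U'_{\leq\be})\setminus(\LL\setminus\LL^\circ)$, which meets $\LL$ in $\LL^\circ$.
By naturality of the Thom isomorphism, the map $\Hh_a^\be(\cQ)\to\Hh_a^\be$ is identified with $\Hh_{a-2c}(\LL^\circ)\to\Hh_{a-2c}(Z)$.
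With Step 2, this proves (ii).
\end{proof}

\subsection{Minimal models}

We record three standard facts in the form we need.
We use non-unital $A_\infty$-functors.
This is harmless, since an equivalence between unital categories is unital up to coherent homotopy \cite[\S 5.4.3]{Lur}.

\begin{lemm}\label{lemm:min}
Let $S$ be a noetherian ring and $\fn$ a maximal ideal.
Let $\cA$ be a dg $S$-category in which the cohomology of each morphism complex lies in one degree and is flat and $\fn$-adically complete.
Let $\widehat\cA$ be the termwise completion of a cofibrant replacement of $\cA$.
Then $\widehat\cA$ is quasi-isomorphic to $\cA$, and its morphism complexes are homotopy equivalent to their cohomology.
\end{lemm}

\begin{proof}
Let $C$ be a morphism complex of the replacement, with cohomology $J$, say in degree $0$.
Choose a free module $J_0$ and a map $J_0\to J$ which is bijective modulo $\fn$.
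By flatness, $\widehat J_0=J$.
Lift this map to $J_0\to C$.
The cone is contractible modulo $\fn$.
If $h$ lifts a contraction to the completed cone, then $\partial h+h\partial$ is invertible.
So the completed cone is contractible, and $J\to\widehat C$ is a homotopy equivalence.
The map $J=\Hh^0(C)\to\Hh^0(\widehat C)=J$ is the identity, since it is so on the dense image of $J_0$.
\end{proof}

Homotopy transfer \cite{Mar} now gives a \emph{minimal model}: an $\widehat S$-linear $A_\infty$-structure $(m_n)_{n\geq2}$ on $\Hh^\bullet\cA$, with an $A_\infty$-quasi-isomorphism to $\widehat\cA$.
An $A_\infty$-functor which is a homotopy equivalence on morphism complexes has a homotopy inverse.
By applying the lemma to each term of a chain of quasi-isomorphisms, we see that quasi-isomorphic categories have isomorphic minimal models.

\begin{lemm}\label{lemm:HKR}
Let $S$ be a complete noetherian local $K$-algebra, and suppose $R=S[\![x_1,\dots,x_m]\!]$.
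Then $\HH^j_S(R)\cong\bigwedge^jR^m$, and the map $\HH^j_S(R)\to\HH^j_K(R)$ is injective.
\end{lemm}

\begin{proof}
Put $R_0=S[x_1,\dots,x_m]$.
The Hochschild chain complexes of $R_0$ and of $R$, with coefficients in $R$, consist of flat $R$-modules.
Modulo the maximal ideal of $R$, they compute $\Tor(\kappa,\kappa)$ over $\kappa[x]$ and over $\kappa[\![x]\!]$, and these agree.
So the cone of the comparison map is contractible modulo each power of the maximal ideal.
As $R$ is complete, $\HH^\bullet_S(R)=\HH_S^\bullet(R_0,R)$, which the Koszul complex computes.
A class is determined by its antisymmetrised values on the $x_i$.
These values vanish on $K$-linear coboundaries, which gives the injectivity.
\end{proof}

\begin{lemm}\label{lemm:tors}
Let $(m_j)$ be a minimal $A_\infty$-structure on a $\Z$-torsion-free graded category, with $m_j=0$ for $2<j<n$.
If it is isomorphic to the structure given by $m_2$ alone, then the Hochschild class of $m_n$ is killed by a non-zero integer.
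\end{lemm}

\begin{proof}
We may assume that the isomorphism $f$ has $f_1=\mathrm{id}$.
Suppose that its first non-zero higher component $f_j$ has $j<n-1$.
Then $f_j$ is a Hochschild cocycle.
After tensoring with $\mathbb Q$, the exponential of the corresponding coderivation is an automorphism of the structure $m_2$.
Composing with its inverse kills $f_j$.
After finitely many steps, $m_n$ is the coboundary of $\pm f_{n-1}$.
Only bounded denominators have been introduced in this component.
\end{proof}

\subsection{A formality criterion}

Let $\cA$ be a dg $K$-category whose objects are the Borel subgroups of $G$, with given identifications $\Hh^0\cA(B,B)=R$.
Consider the following conditions.
\begin{itemize}
\item[(a)] As an $R$-bimodule, $\Hh^\bullet\cA(B,B')$ is isomorphic to $R$ placed in degree $d\,\delta(B,B')$. If $\delta(B,B')+\delta(B',B'')=\delta(B,B'')$, then the product of generators is a generator.
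\item[(b)] The category $\cA$ is linear over a noetherian $K$-algebra $S$. The induced map $S\to R$ makes $R$ a power series ring in at most $(d+1)r$ variables over the completion of $S$ at a maximal ideal.
\item[(c)] Let $M$ be a maximal proper Levi subgroup, and $P^\pm=MN^\pm$ its two parabolic subgroups. There is a dg category $\cB_M$ whose objects are the Borel subgroups of $M$, with fully faithful functors $i^\pm:\cB_M\to\cA$. These send $B$ to $BN^\pm$ and induce the same identifications with $R$. Both $\cB_M$-bimodules $\cA(i^\pm-,i^\mp-)$ are quasi-isomorphic to $\cB_M[-d|\Phi_{N^+}|]$.
\end{itemize}
Below, isomorphisms and quasi-isomorphisms are required to be the identity on objects and on $R$.

\begin{theo}\label{theo:rigid}
Suppose that $\cA$ satisfies \textup{(a)}, \textup{(b)} and \textup{(c)}.
\begin{enumerate}
\item If $\Hh^\bullet\cB_M\cong R\otimes\cN_M$ for all $M$, then $\Hh^\bullet\cA\cong R\otimes\cN$.
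\item If $d\geq4$ and $\cB_M\simeq R\otimes\cN_M$ for all $M$, then $\cA\simeq R\otimes\cN$.
\end{enumerate}
\end{theo}

\begin{proof}
\emph{Step 1: opposite parabolic subgroups.}
Fix $M$, and take the full subcategory of $\cA$ on the Borel subgroups contained in $P^+$ or in $P^-$.
Redefine as zero every composition which goes from one side to the other and back.
This gives a dg category $\cA^\sharp$, with the same cohomology category as the full subcategory, by (a).
It depends only on the two diagonal blocks and the two off-diagonal bimodules.
So (c) gives
\begin{equation}\label{eq:sharp}
\cA^\sharp\simeq\cB_M\otimes\cN_1,
\end{equation}
where $\cN_1$ is the nil-Coxeter category with two objects and generators of degree $d|\Phi_{N^+}|$.

The category $\cN_M\otimes\cN_1$ is isomorphic to the corresponding full subcategory of $\cN$.
Indeed, the two differ only by Koszul signs.
These signs are the cup product of two parity cocycles defined on all sequences of objects, so they form a coboundary.

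The operation $\sharp$ also applies to minimal models and to $A_\infty$-functors: one discards the components along sequences which change side at least twice.
The $A_\infty$-relations are preserved.
For a sequence with at most one change they are unaltered, and for any other sequence every term vanishes.
Hence $\sharp$ takes a minimal model of $\cA$ to one of $\cA^\sharp$.

\emph{Step 2: proof of \textup{(i)}.}
Choose generators in (a).
Products whose lengths do not add vanish for degree reasons.
The other structure constants form a $2$-cocycle on $\Gamma_{\leq0}$ with values in $R^\times$.
By Proposition~\ref{prop:gallery} with $\be=0$, its class lies in $\Hom(\Hh^0_2,R^\times)$ and is detected on cubes.
The cube of a flag lies in $\cA^\sharp$ for $M=M_{r-1}$, and there the class is trivial by \eqref{eq:sharp}.
So we can rescale the generators to make all the constants equal to $1$.

\emph{Step 3: Hochschild cohomology.}
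Replace $S$ by its completion and $\cA$ by $\widehat\cA$, using Lemma~\ref{lemm:min}.
Take an $S$-linear minimal model $(m_n)$ on $R\otimes\cN$.

A Hochschild cochain of arity $n$ assigns an $S$-linear map $R^{\otimes n}\to R$ to each sequence $(B_0,\dots,B_n)$.
By \eqref{eq:excess}, its component on sequences of excess $\be$ has internal degree $-2d|\be|$.
This degree is even, so the differential has no Koszul signs.
A face of a sequence occurs in the differential exactly when it has the same excess as the sequence.

So the component of excess $\be$ is the diagonal of the bicosimplicial module of homomorphisms from the chains of $(\Gamma_{\leq\be},\Gamma_{<\be})$ to the Hochschild cochains of $R$.
Since $\Hh^\be_\bullet$ is free, the Eilenberg--Zilber theorem gives
\begin{equation}\label{eq:HH}
\HH^n_\be=\bigoplus_{a+j=n}\Hom\big(\Hh_a^\be,\HH^j_S(R)\big).
\end{equation}
The same formula holds for the cube of an adapted flag, and with $K$ in place of $S$.
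It is compatible with the restriction maps.

\emph{Step 4: proof of \textup{(ii)}.}
Suppose that $m_j=0$ for $2<j<n$.
Then $m_n$ is a cocycle of internal degree $2-n$.
It is a sum of cocycles $m_\be$ with $n=2d|\be|+2$.
We show that each class $[m_\be]$ vanishes.

Suppose first that $e_H\geq1$ for all $H$, so that $|\be|\geq r$.
By \eqref{eq:HH}, Proposition~\ref{prop:gallery}\,(i), Lemma~\ref{lemm:HKR} and (b), the group $\HH^n_\be$ vanishes for $n>2|\be|+(d+2)r$.
Since $d\geq4$, we have
\begin{equation}\label{eq:ineq}
n=2d|\be|+2>(d+4)|\be|\geq2|\be|+(d+2)r.
\end{equation}

Suppose next that some $e_H$ is zero.
By Proposition~\ref{prop:gallery}\,(ii), it suffices to show that $[m_\be]$ vanishes on the cube $\cQ$ of each adapted flag.
For such a flag $e_r=0$.
Take $M=M_{r-1}$.
A sequence of excess $\be$ in $\cQ$ changes side at most once, so $m_\be$ is unchanged by $\sharp$ on $\cQ$.

By \eqref{eq:sharp} and the hypothesis on $\cB_M$, the category $\cA^\sharp$ is formal over $K$.
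By Lemma~\ref{lemm:tors}, the restriction of $[m_\be]$ to $\cQ$ is therefore a torsion class in $K$-linear Hochschild cohomology.
By \eqref{eq:HH} for $\cQ$ and Lemma~\ref{lemm:HKR}, the $S$-linear group is torsion-free and injects into the $K$-linear one.
So the restriction is zero.

Thus $m_n$ is a coboundary.
An isomorphism whose only higher component has arity $n-1$ removes it.
As $n$ increases, the composite of these isomorphisms stabilises in each arity.
In the limit all the $m_n$ with $n\geq3$ vanish.
\end{proof}

\section{Application to the Langlands correspondence}

\subsection{Formality of the two categories}

We pass to ind-completions.
Propositions~\ref{prop:aut} and~\ref{prop:gal} extend to them.
Indeed, both sides take colimits in the first variable to limits, and commute with filtered colimits in the second variable when the first is compact.
We have $\REnd(I)=R$.

\begin{lemm}\label{lemm:abc}
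The functors $i_P$ and $\Eis_P$ are fully faithful on $\cC_M$ and $\cE_M$.
The categories $\cA_G$ and $\cA'_G$ satisfy \textup{(a)}, \textup{(b)} and \textup{(c)}, with $\cB_M=\cA_M$ and $\cB_M=\cA'_M$ respectively.
\end{lemm}

\begin{proof}
By Yoneda's lemma, the equivalence of Proposition~\ref{prop:aut} has the form $f\mapsto i_P(f)\circ t_Y$, for a natural map $t_Y:i_QY\to i_{P'}Y[d\delta]$.
Take $Q=P$.
Then $i_P(f)\circ t_Y=1$ for some $f$, and $t_Y$ commutes with $i_P(f)$ by naturality.
So $t_Y$ is invertible and $i_P$ is fully faithful.
Taking $L=M$ maximal and $Q$ opposite to $P$ gives (c).
Taking $L=M=T$ gives the first part of (a).

For the second part of (a), induction on $\delta(B',B'')$ reduces us to the case where $B'$ and $B''$ are adjacent.
Let $P$ be the subgroup they generate, and take $Q=B$.
Since the lengths add, $P'=B'$.
So composition with $t_I$ is an equivalence
\[
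\RHom(i_{B'}I,i_{B_1}I)\simeq\RHom(i_BI,i_{B_1}I)[d\,\delta(B,B')]
\]
for $B_1=B'$ and for $B_1=B''$.
The first case shows that $t_I$ is a generator, and the second is the assertion.

The same arguments with arrows reversed, using Proposition~\ref{prop:gal}, give full faithfulness of $\Eis_P$, and (a) and (c) for $\cA'_G$.

For (b), let $Z$ be the maximal central torus of $G$.
The category $\cA_G$ is linear over $S=\Lambda(Z)\otimes_\OO K$.
Since $T\cong Z\times(F^\times)^r$, the ring $R$ is a power series ring in $(d+1)r$ variables over a completion of $S$.
The category $\cA'_G$ is linear over $S=R$, through the section chosen in Lemma~\ref{lemm:pres}.
\end{proof}

\begin{rema}
Take $F=\Qp$ and replace $I$ by $\chi$ in this proof.
It shows that the Yoneda product of the extension classes attached to two successive, distinct walls is non-zero.
This is the obstruction behind \cite[Th\'eor\`eme 1.1]{Hau2} for three distinct characters.
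\end{rema}

\begin{theo}\label{theo:formal}
We have $\Hh^\bullet\cA_G\cong R\otimes\cN\cong\Hh^\bullet\cA'_G$.
If $d\geq4$, then $\cA_G\simeq R\otimes\cN\simeq\cA'_G$.
All these maps are the identity on objects and on $R$.
\end{theo}

\begin{proof}
For a torus, both categories are $R$.
The character $\chi$ is regular for each Levi subgroup $M$, and Section~\ref{sec:adj} applies with $M$ and $A_M$ in place of $G$ and $A$.
So the result follows by induction on the semisimple rank, from Lemma~\ref{lemm:abc} and Theorem~\ref{theo:rigid}.
\end{proof}

\subsection{The embedding}

\begin{theo}\label{theo:main}
Suppose $d\geq4$.
There is an exact $K$-linear equivalence $\fA:\cC_G\to\cE_G\subset D^b_{\mathrm{coh}}(\fX)$ such that $\fA\circ i_B\simeq\Eis_B$ for all $B$.
\end{theo}

\begin{proof}
The thick subcategories generated by the $i_BI$ and by the $\Eis_BI$ are the categories of perfect modules over $\cA_G$ and $\cA'_G$.
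Theorem~\ref{theo:formal} gives an equivalence $\fA$ between them.
It sends $i_BI$ to $\Eis_BI$, and induces the identity on their endomorphism ring $R$.

That ring is concentrated in degree $0$, so maps from it to itself are determined by their effect on cohomology.
Hence $\fA\circ i_B\simeq\Eis_B$ on the thick subcategory generated by $I$.
Since $R$ is regular, $\kappa$ has a finite resolution by finite sums of copies of $I$.
So this subcategory contains $\cC_T$.
In particular $\fA(i_B\chi)\simeq\Eis_B\kappa$, and $\fA$ restricts to an equivalence $\cC_G\to\cE_G$.
\end{proof}

\begin{coro}\label{coro:par}
Suppose $d\geq4$.
For each parabolic subgroup $P=MN$, there is an equivalence $\fA_P:\cC_M\to\cE_M$ such that $\fA\circ i_P\simeq\Eis_P\circ\fA_P$.
It satisfies the conclusion of Theorem~\ref{theo:main} for $M$.
\end{coro}

\begin{proof}
The functors $i_P$ and $\Eis_P$ are fully faithful, and $\fA$ matches the generators of their images.
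\end{proof}

\begin{coro}\label{coro:yoneda}
Suppose $d\geq4$.
For $Y\in\cC_T$, the dg category formed by the $i_BY$ is quasi-isomorphic to $\REnd_T(Y)\otimes\cN$.
In the Banach case, for $Y=\chi$, it is formal with cohomology $\bigwedge^\bullet\Hom_{\mathrm{cont}}(T,E)\otimes\cN$.
\end{coro}

\begin{proof}
The first assertion holds for $Y=I$ by Theorem~\ref{theo:formal}.
It extends to the thick subcategory generated by $I$.
In the Banach case $\REnd_T(\chi)=\REnd_R(E)$, which is formal by Koszul duality.
Its cohomology is the exterior algebra on the tangent space of $R$.
\end{proof}

\begin{rema}
The hypothesis $d\geq4$ enters only in \eqref{eq:ineq}.
For smaller $d$, the obstruction groups in which every hyperplane is recrossed can be non-zero.
For $\GL_2(\Qp)$, for instance, they contain the bivector fields on the deformation space of $\chi$ with fixed central character.
We expect Theorem~\ref{theo:main} to hold for all $d$, but a proof must use more than conditions (a), (b) and (c).
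\end{rema}

\end{document}
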